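\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,array}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ein}{\mathrm{Ein}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\newcommand{\done}{\hfill$\Box$\medskip}
\def\p{\partial}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[theo]{Remark}
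\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{The negative modes of toric gravitational instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a toric ALF gravitational instanton $(M,g)$ is linearly stable only if it is
hyper--K\"ahler. In every other case its Lichnerowicz operator has exactly $b_2(M)$ negative
eigenvalues on torus--invariant tensors. Instability was previously known for the Hermitian
instantons, which have $b_2\leq2$. The proof starts from the rational twistor patching matrix of
Dunajski, Mason and Tod. Moving its poles changes the cone angles on the axes monotonically, and we
turn each such deformation into a destabilising perturbation. In particular the Chen--Teo instantons
have two invariant negative modes, and the Morse index of Ricci--flat ALF four--manifolds is unbounded.
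\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A complete Ricci--flat manifold $(M,g)$ is linearly stable if
\be\label{Q}
Q(h,h)\equiv\int_M\big(|\nabla h|^2-2R_{acbd}h^{ab}h^{cd}\big)\,\vol\ \geq\ 0
\ee
for all compactly supported symmetric tensors $h$. The operator belonging to $Q$ is the Lichnerowicz
Laplacian $\Delta_L$. Its $L^2$ eigentensors with negative eigenvalue are the negative modes of $g$,
and their number $\ind(g)$ is the Morse index. A parallel spinor forces stability \cite{Wang,DWW},
so hyper--K\"ahler metrics have no negative modes. It is a long--standing question whether,
conversely, stability forces special holonomy (see \cite{DWW,Ach} for the compact case).

For asymptotically locally flat (ALF) gravitational instantons the evidence has been gathered one
family at a time. Euclidean Schwarzschild has one negative mode \cite{GPY}, and negative modes were
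later found for Taub--bolt \cite{Young} and Kerr \cite{MPS}. Biquard and Ozuche \cite{BO} proved that
every conformally K\"ahler ALF instanton which is not half conformally flat is unstable. This added the
Chen--Teo family \cite{CT} and covered all examples known in 2023. These metrics are toric, with
$n\leq3$ fixed points of the torus, called nodes. Li and Sun \cite{LS} have since constructed toric
instantons with arbitrarily many nodes, and a further one with $n=4$ appears in \cite{ADN2}. They are
not Hermitian, so the method of \cite{BO} does not apply. To our knowledge nothing was known about
their stability.

In this paper we answer the question for all toric ALF instantons, asymptotically flat (AF) ones
included, and we count the modes. Let $\ind_T(g)\leq\ind(g)$ be the number of negative modes which
are invariant under the torus.

\begin{theo}\label{main}
Let $(M,g)$ be a toric ALF gravitational instanton with $n$ nodes. If $g$ is not hyper--K\"ahler
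then $n\geq2$ and
\[
\ind_T(g)=n-1=b_2(M).
\]
The multi--Taub--NUT metrics are therefore the only linearly stable toric ALF instantons.
\end{theo}

Our tool is the patching matrix of Dunajski, Mason and Tod \cite{DMT}. They show that a toric
instanton is encoded in a rational $2\times2$ matrix with simple poles at the nodes, and that any such
matrix can be turned back into a Ricci--flat metric by linear algebra. Most of these metrics have
conical singularities, which \cite{DMT} seeks to remove in order to find new instantons. Here the
singular metrics are the source of the perturbations. The argument has three parts.
\begin{enumerate}
\item The patching matrix is equivalent to a diagonal matrix $A$ of node positions, a reflection $S$
of $\R^n$ and a vector $u$. The rod vectors are minors formed from $S$ and $u$.
\item The nodes can be moved freely while the directions of the rod vectors stay fixed. The rod vectors
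are then rescaled by factors $e^{b_j}$, and $\sum_j\dot b_j(\dot a_{j+1}-\dot a_j)$ is a sum of squares.
\item A harmonic function on the orbit space removes the cone angles without creating scalar
curvature. The linearised Einstein operator, evaluated on the resulting perturbation, is a negative
multiple of this sum of squares.
\end{enumerate}

Several ingredients have precedents. Conical metrics were used to detect the Schwarzschild mode in
\cite{WY,GR}, and the dependence of cone angles on rod lengths underlies \cite{KL,LS}. Andersson, Dahl
and Nilsson give a solitonic description of toric instantons \cite{ADN1}, and a closed formula in terms
of Hankel determinants of a positive measure on the nodes \cite{ADN3}. In \cite{ADN2} they use a
convexity principle adapted from Aksteiner. Propositions \ref{metric} and \ref{move} below should be
seen as relatives of those results, and we claim no priority for positivity of the residues or for
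convexity as such. Our upper bound on $\ind_T$ is an infinitesimal version of Brill's mass argument
\cite{Brill,Dain}, which was adapted to toric four--manifolds in \cite{AKK}. What is new is the passage
from these finite--dimensional data to the spectrum of $\Delta_L$.

In \S\ref{s2} we fix notation and state what we need from \cite{DMT}. Parts (1), (2) and (3) are
carried out in \S\ref{s3}, \S\ref{s4} and \S\ref{s5}, and they give $\ind_T\geq n-1$. The opposite
inequality is proved in \S\ref{s6}, and \S\ref{s7} lists the consequences for known instantons.
Appendix \ref{app} contains the local estimates near the axes and at infinity.

\section{Toric instantons and their perturbations}\label{s2}
By a toric ALF instanton we mean a complete, simply connected, Ricci--flat four--manifold with an
effective isometric action of $T^2$ which has a fixed point, and whose metric approaches
\[
(d\tau+2N\cos\theta\,d\phi)^2+d\rho^2+\rho^2(d\theta^2+\sin^2\theta\,d\phi^2)
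\]
at infinity, with $\p_\tau,\p_\phi$ generating the action. We allow $N=0$, and the orbits of $\p_\tau$
need not close.

\subsection{Normal form and rods}
The orbit space is a half--plane $r\geq0$, and \cite{KL,DMT}
\be\label{weyl}
g=q+J,\qquad q=\Omega^2(dr^2+dz^2),\qquad \det J=r^2,
\ee
where $J$ is the metric on the orbits, written in the basis $(\p_\tau,\p_\phi)$. The functions $\Omega$
and $J$ are real analytic for $r>0$. On invariant integrands $\vol=|T^2|\,\Omega^2r\,dr\,dz$, where
$|T^2|=\int d\tau\,d\phi$.

The nodes $a_1<\dots<a_n$ cut the line $r=0$ into rods $R_0,\dots,R_n$, with $R_j=(a_j,a_{j+1})$, and
$b_2(M)=n-1$ \cite{Nil}. On $R_j$ the kernel of $J$ is spanned by a constant rod vector $l_j$,
normalised by $J(l_j,l_j)/(\Omega^2r^2)\to1$. We choose $\p_\phi=l_n$. At a node
$\Omega=|dr|^{-1}$ tends to infinity. We write
\[
z-a_i+\mathrm{i}r=d_i\,e^{\mathrm{i}\theta_i},\qquad \rho=\sqrt{r^2+z^2}.
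\]

For any invariant metric $q+J$, with $r=\sqrt{\det J}$ and $C=J^{-1}dJ$, the Ricci tensor has no mixed
part. Its vertical and horizontal parts are given by
\be\label{ricci}
J^{-1}\Ric^{v}=-\frac1{2r}\operatorname{div}_q(rC),\qquad
\Ric^{h}=K_q\,q-\frac{\nabla dr}{r}+\frac{dr^2}{r^2}-\frac14\tr(C\otimes C),
\ee
where $K_q$ is the Gauss curvature. The horizontal trace of the Einstein tensor is therefore
\be\label{htrace}
\tr_q\Ein=r^{-1}\operatorname{div}_q(dr).
\ee

\subsection{The patching matrix}
Let $g_0=\diag(1,-1)$, $\epsilon=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and
$\langle vv'\rangle=v^t\epsilon v'$. Consider matrices
\be\label{P}
P(w)=g_0+\sum_i\frac{v_iv_i^t}{w-a_i},\qquad \det P=-1,
\ee
where each $v_i\neq0$ is either real or purely imaginary. (This absorbs the signs $e_i$ of \cite{DMT}.)
The determinant condition is equivalent to the existence of real numbers $\pi_i$ with
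\be\label{pi}
\Big(g_0+\sum_{j\neq i}\frac{v_jv_j^t}{a_i-a_j}\Big)\epsilon v_i=\pi_iv_i ,
\ee
because \eqref{pi} says that $\det P$ has no pole at $a_i$. Let $U_1,U_2$ be the columns of the matrix
with rows $v_i^t$, and set
\[
\zeta_i=\frac{z-a_i-d_i}{r},\qquad \Lambda=\diag(\zeta_i),\qquad
\Gamma_{ii}=\frac{\pi_id_i}{\zeta_i},\qquad
\Gamma_{ij}=\frac{\langle v_iv_j\rangle}{\zeta_i-\zeta_j}\quad(i\neq j).
\]

\begin{theo}[{\cite[Theorems 3.1 and 5.1, Propositions 6.1 and 6.5]{DMT}}]\label{dmt}
Given \eqref{P}, let $E=1+U_2^t\Lambda^{-1}\Gamma^{-1}U_1$ and $\omega=r\,U_1^t\Gamma^{-1}U_1$. Then
\be\label{dmtmetric}
J=\frac1E\begin{pmatrix}1&\omega\\ \omega&r^2E^2+\omega^2\end{pmatrix},\qquad
\Omega^2=\mathrm{const}\cdot E\,\det\Gamma\,\prod_i\frac{\zeta_i}{d_i}
\ee
define a Ricci--flat metric \eqref{weyl} wherever $\Gamma$ is invertible and $E\neq0$. Every toric ALF
instanton is given near $R_n$ by \eqref{dmtmetric}, for a matrix \eqref{P} whose poles lie at nodes.
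\end{theo}

\subsection{The second variation}
The curvature of an instanton is $O(\rho^{-3})$ (Lemma \ref{local}). Hence $\Delta_L$ is self--adjoint
with essential spectrum in $[0,\infty)$, and $Q$ is continuous on the completion $\cH$ of the compactly
supported tensors in the norm $\|\nabla h\|+\|h/(1+\rho)\|$. Here $\|\cdot\|$ and $(\cdot,\cdot)$ refer
to $L^2$. By the min--max principle, $\ind_T$ is the largest dimension of a space of invariant tensors
in $\cH$ on which $Q$ is negative definite. Negative modes are trace--free and divergence--free, since
trace and divergence intertwine $\Delta_L$ with non--negative operators.

Let $\beta h=-\operatorname{div}h+\frac12d\tr h$, and let a prime denote linearisation at $g$. From
$\Ric'(h)=\frac12\Delta_Lh-\mathrm{Sym}\,\nabla\beta h$ \cite[1.174]{Besse} we obtain
\be\label{E}
\cE(h,k)\equiv\int_M\langle\Ein'(h),k\rangle\,\vol
=\tfrac12Q(h,k)-(\beta h,\beta k)-\tfrac14(d\tr h,d\tr k).
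\ee
The right--hand side extends $\cE$ to a continuous symmetric form on $\cH$. It annihilates every Lie
derivative $\mathcal L_Xg$ which belongs to $\cH$. For a function $\varphi$,
\be\label{conf}
\cE(h,\varphi g)=-(\beta h+\tfrac12d\tr h,\,d\varphi),\qquad
\cE(\varphi g,\varphi g)=-3\|d\varphi\|^2 .
\ee
Conformal directions make $\cE$ negative without producing negative modes. The next lemma discards them.

\begin{lemma}\label{crit}
Let $\mathcal V\subset\cH$ be a finite--dimensional space of invariant tensors on which $\cE$ is
negative definite. If $\cE(h,\varphi g)=0$ for all $h\in\mathcal V$ and $\varphi\in C_c^\infty(M)$, then
$\ind_T\geq\dim\mathcal V$.
\end{lemma}
\pf
We have $\beta(\mathcal L_Xg)=\nabla^*\nabla X$. These one--forms, for compactly supported $X$, are dense
in $L^2$: a form orthogonal to all of them is harmonic and $L^2$, so it is parallel by completeness,
and zero because the volume is infinite.

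Fix a norm $|\cdot|$ on $\mathcal V$ and $\delta>0$. We can choose a compactly supported $X$, linear in
$h$ and invariant after averaging, such that $\tilde h=h+\mathcal L_Xg$ has
$\|\beta\tilde h\|\leq\delta|h|$. By continuity $\cE(\tilde h,\varphi g)=0$ also for
$\varphi=\tr\tilde h$, so \eqref{conf} gives $\|d\tr\tilde h\|\leq2\|\beta\tilde h\|$. Then \eqref{E}
gives $Q(\tilde h,\tilde h)\leq2\cE(h,h)+4\delta^2|h|^2$, which is negative definite for small $\delta$.
\done

\section{The patching matrix as a reflection}\label{s3}
\subsection{Algebraic data}
Given \eqref{P}, put $A=\diag(a_i)$ and $u=U_1$. Let $S$ be the symmetric matrix of \cite[\S7.2]{DMT},
\[
S_{ii}=\pi_i,\qquad S_{ij}=\frac{\langle v_iv_j\rangle}{a_i-a_j}\quad(i\neq j).
\]

\begin{lemma}\label{data}
We have $U_2=Su$ and
\be\label{triple}
S=S^t=S^{-1},\qquad [A-uu^t,S]=0 .
\ee
Conversely, a real solution of \eqref{triple} for which all $v_i=(u_i,(Su)_i)^t$ are non--zero defines a
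matrix \eqref{P}. If $S$ commutes with a diagonal matrix which is not scalar, then $S=\pm\Id$.
\end{lemma}
\pf
Equation \eqref{pi} reads $g_0\epsilon v_i=\sum_jS_{ij}v_j$. Since $g_0\epsilon$ exchanges the two
components, $S$ exchanges $U_1$ and $U_2$. The definition of $S_{ij}$ becomes $[A,S]=[uu^t,S]$. Hence
$[A,S^2]=[uu^t,S^2]=0$, and $S^2$ is diagonal. It fixes $U_1$ and $U_2$, and no $v_i$ vanishes, so
$S^2=\Id$. Reversing these steps gives the converse.

If $S$ commutes with a non--scalar diagonal matrix, the indices split into two non--empty sets with
$\langle v_iv_j\rangle=0$ whenever $i$ and $j$ lie in different sets. All the $v_i$ are then parallel.
So $S$ is diagonal, and $v_i=u_i(1,S_{ii})^t$ shows that its entries are equal.
\done

\subsection{Metric reconstruction}
Let $D=\diag(d_i)$ and $B_\pm=D\pm(z\Id-A)$, so that $B_\pm\geq0$ and $B_+B_-=r^2\Id$. Define
\be\label{G}
G=\tfrac12(B_++SB_-S)+uu^t=\tfrac12\big(D+SDS+U_1U_1^t+U_2U_2^t\big).
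\ee
The two expressions agree by \eqref{triple}. For real data the second one shows that $G$ is positive
definite on the whole closed half--plane. Indeed, a null vector must lie in $\ker D$. This kernel is
trivial except at a node $a_i$, where it is spanned by the basis vector $\mathbf e_i$, and $v_i\neq0$.

\begin{prop}\label{metric}
For real data the metric \eqref{dmtmetric} is defined on all of $r>0$. With a suitable choice of the
constant, $\Omega^2=\det G/\det D$, and for $c=(c_1,c_2)$
\be\label{J}
\begin{split}
J(c,c)=r^2c_2^2+\min_{\xi\in\R^n}\Big\{&(c_1+u^t\xi)^2+\tfrac12\,\xi^tB_+\xi\\
&+\tfrac12(S\xi+2c_2u)^tB_-(S\xi+2c_2u)\Big\}.
\end{split}
\ee
Every toric ALF instanton is of this form, with real data and with a pole at each node.
\end{prop}
\pf
We allow imaginary $v_i$ until Step 3.

\step{Step 1: the conformal factor.}
From $a_i=z-\frac r2(\zeta_i-\zeta_i^{-1})$ and $d_i/\zeta_i=-\frac r2(1+\zeta_i^{-2})$ we get
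$\Gamma=-\frac r2(S+\Lambda^{-1}S\Lambda^{-1})$. As $B_\mp=-r\Lambda^{\pm1}$, this is
\[
\Gamma=HS\Lambda^{-1},\qquad H\equiv\tfrac12(B_++SB_-S)=G-uu^t .
\]
For real data $H>0$ when $r>0$. In all cases $H=z\Id-A$ on the axis above the poles. With
$y=SB_-u$ we find
\[
E=1+u^tH^{-1}u=\frac{\det G}{\det H},\qquad \omega=-y^tH^{-1}u,\qquad
\Omega^2=\mathrm{const}\cdot\frac{\det G}{\det D}.
\]
The normalisation $l_n=\p_\phi$ means $\Omega^2=E$ on $R_n$, and it makes the last constant $1$.

\step{Step 2: the Gram matrix.}
Apply the identity $B(B+N)^{-1}B=B-(B^{-1}+N^{-1})^{-1}$ with $B=B_-$ and $N=SB_+S$. It gives
$y^tH^{-1}y=2u^tB_-u-r^2(E-1)$. Together with $G^{-1}=H^{-1}-E^{-1}H^{-1}uu^tH^{-1}$ this turns
\eqref{dmtmetric} into
\be\label{Jrat}
J=\begin{pmatrix}1&0\\0&r^2+2u^tB_-u\end{pmatrix}
-\begin{pmatrix}u^tG^{-1}u&u^tG^{-1}y\\u^tG^{-1}y&y^tG^{-1}y\end{pmatrix}.
\ee
For real data, completing the square in $\xi$ shows that \eqref{J} is the same as \eqref{Jrat}.

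\step{Step 3: the data of an instanton are real.}
The identity $\Omega^2\det D=\det G$ holds near $R_n$, hence for all $r>0$ by analyticity, and likewise
\eqref{Jrat}. Since $\Omega$ is unbounded at each node, each node is a pole. At the node $a_j$,
\[
G=\sum_{i<j}d_i\,\mathbf e_i\mathbf e_i^t+uu^t+\sum_{i>j}d_i\,(S\mathbf e_i)(S\mathbf e_i)^t,
\qquad \det G=(\det C_j)^2\prod_{i\neq j}d_i,
\]
where $C_j$ has columns $\mathbf e_1,\dots,\mathbf e_{j-1},u,S\mathbf e_{j+1},\dots,S\mathbf e_n$. If
$\det C_j=0$ then $\det G=O(d_j)$ and $\Omega$ is bounded, which is false. So
$\Omega^2d_j\to(\det C_j)^2>0$. Let $v_k\in\varepsilon_k\R^2$ with $\varepsilon_k\in\{1,\mathrm i\}$. Then
$u_k\in\varepsilon_k\R$ and $S_{kl}\in\varepsilon_k\varepsilon_l\R$, so that
$\det C_j\in\varepsilon_j\R$. Therefore $\varepsilon_j=1$.
\done

If $S=\pm\Id$ then $\Omega^2=E=1+\sum u_i^2/d_i$ and $\omega=\mp\sum u_i^2(1-\cos\theta_i)$. This is the
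hyper--K\"ahler multi--Taub--NUT metric.

\subsection{Rod vectors}
A subscript $>j$ on a vector or matrix will mean that only the indices $j+1,\dots,n$ are kept.

\begin{prop}\label{rods}
For real data, $\Omega^2J=\lambda_j\otimes\lambda_j$ on $R_j$, where $\lambda_j$ is the covector
\be\label{lambda}
\lambda_j(c)=\det\begin{pmatrix}c_1&u_{>j}^t\\2c_2\,u_{>j}&S_{>j}\end{pmatrix}.
\ee
If $\lambda_j\neq0$, the normalised rod vector is given by $\det(c,l_j)=\pm\lambda_j(c)$.
\end{prop}
\pf
On $R_j$ formula \eqref{J} becomes
\[
J(c,c)=\min_\xi\Big\{(c_1+u^t\xi)^2+\sum_{i\leq j}d_i\xi_i^2
+\sum_{i>j}d_i\big((S\xi)_i+2c_2u_i\big)^2\Big\}.
\]
This is $\min|L\xi+\gamma|^2$ for an $(n+1)\times n$ matrix $L$ with $L^tL=G$. The minimum equals
$\det(L\,|\,\gamma)^2/\det G=\lambda_j(c)^2\det D/\det G$, which is the first claim.

Near the rod $J$ is smooth in $(z,r^2)$, so $J(c,l_j)=O(r^2)$. Then $\det J=r^2$ gives
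$J(c,c)J(l_j,l_j)=r^2\det(c,l_j)^2+O(r^4)$, and the second claim follows.
\done

\begin{rmk}
Since $S=S^{-1}$, complementary principal minors of $S$ agree up to the factor $\det S$. So for
instantons \eqref{lambda} confirms the formula for the rod vectors conjectured in \cite[\S7.2]{DMT}.
\end{rmk}

\section{Moving the nodes}\label{s4}
Fix real data $(A,S,u)$. Let $\fp$ be the space of symmetric matrices which anticommute with $S$, and
let $\Pi(N)=\frac12(N-SNS)$ be the orthogonal projection of symmetric matrices onto $\fp$. Elements of
$\fp$ are trace--free. For $Y,Y'\in\fp$ set
\be\label{B}
\cB(Y,Y')=\sum_{i,j}|a_i-a_j|\,Y_{ij}Y'_{ij}+2\,(Yu)^t(Y'u).
\ee
This form is positive definite. If $\cB(Y,Y)=0$ then $Y$ is diagonal and $Yu=0$. Hence also
$YSu=-SYu=0$, so $Y_{ii}v_i=0$ for all $i$, and $Y=0$.

\begin{prop}\label{move}
For diagonal $A'$ near $A$ there are real data $(A',S',u')$, smooth in $A'$ and equal to $(A,S,u)$ at
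$A'=A$, such that
\[
\lambda'_j=e^{b_j}\lambda_j\quad(j=0,\dots,n),\qquad b_0=b_n=0 .
\]
Along $A'=A+s\dot A$ the derivatives at $s=0$ are $\dot b_j=2\sum_{i>j}Y_{ii}$, where $Y\in\fp$ is
determined by
\be\label{Y}
\cB(Y,Y')=\tr(\dot AY')\qquad\text{for all }Y'\in\fp .
\ee
If $S\neq\pm\Id$, then $Y=0$ only when $\dot A$ is scalar.
\end{prop}
\pf
For $Y\in\fp$ let $T$ be the lower triangular matrix with positive diagonal such that $TT^t=e^{2Y}$.
Then $\det T=1$, and $O=e^{-Y}T$ is orthogonal. Put
\[
S'=T^tST=O^tSO,\qquad u'=T^tu=O^te^Yu ,
\]
where we used $e^YSe^Y=S$. Thus $S'$ is again a symmetric involution. As $T$ is lower triangular,
$S'_{>j}=T_{>j}^tS_{>j}T_{>j}$ and $u'_{>j}=T_{>j}^tu_{>j}$. By \eqref{lambda},
\[
\lambda_j'=e^{b_j}\lambda_j,\qquad b_j=2\sum_{i>j}\log T_{ii},
\]
and in particular $b_0=b_n=0$.

It remains to impose the second equation in \eqref{triple}, which is
\be\label{constraint}
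\Pi\big(OA'O^t-e^Yuu^te^Y\big)=0 .
\ee
It holds at $(A',Y)=(A,0)$. To first order in $Y$ we have $O=\Id+Z$ and $T=\Id+Y+Z$, with $Z$ skew.
Triangularity of $T$ forces $Z_{ij}=\operatorname{sgn}(i-j)Y_{ij}$, and so
$[A,Z]_{ij}=|a_i-a_j|Y_{ij}$. The linearisation of \eqref{constraint} is
\[
\Pi\big(\dot A-[A,Z]-Yuu^t-uu^tY\big)=0,
\]
and pairing it with $Y'$ gives \eqref{Y}. Since $\cB$ is non--degenerate, the implicit function theorem
solves \eqref{constraint} for $Y$ as a smooth function of $A'$.

Finally, $Y=0$ in \eqref{Y} means $\Pi\dot A=0$, that is $[\dot A,S]=0$. The last claim now follows from
Lemma \ref{data}.
\done

Summation by parts gives the monotonicity mentioned in the Introduction:
\[
\sum_{j=1}^{n-1}\dot b_j\,(\dot a_{j+1}-\dot a_j)=2\tr(\dot AY)=2\cB(Y,Y).
\]
The argument is modelled on the convexity of Kempf--Ness functions \cite{KN}.

\begin{example}[Schwarzschild]\label{schw}
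Take $A=\diag(-m,m)$, $S=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$u=(0,\sqrt{2m})^t$. Then $G$ is the identity matrix times the area radius $m+\frac12(d_1+d_2)$, and
\eqref{lambda} gives $l_1=4m\,\p_\tau$. The solution of \eqref{Y} is
$Y=\frac{\dot m}{2m}\diag(-1,1)$. Hence $\dot b_1=\dot m/m$, as it should be, and
$\cB(Y,Y)=\dot m^2/m$.
\end{example}

\section{Construction of the negative modes}\label{s5}
Let $(A,S,u)$ be the data of an instanton $(M,g)$, and let $\dot A=\diag(\dot a_i)$. Choose a compactly
supported smooth function $V$ of $(z,r^2)$, linear in $\dot A$, which equals $\dot a_i$ near the $i$th
node. Take the Ricci--flat metric belonging to $A+s\dot A$ in Proposition \ref{move}, and pull it back
by $(r,z)\mapsto(r,z+sV)$. The result is a family $g_s$ of Ricci--flat metrics on the open set
$\{r>0\}\subset M$, with the nodes and rod directions of $g$.

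The metric $g_s$ has cone angle $2\pi e^{-b_j}$ along $R_j$. To compensate for this we use the function
\be\label{eta}
\eta=-\frac2\pi\sum_iY_{ii}\,\theta_i ,
\ee
which is harmonic in $(r,z)$ and equals $-\dot b_j$ on $R_j$. Our perturbation is
\be\label{h}
h=\p_sg_s\big|_{s=0}+2\eta\,q .
\ee
It is invariant and depends linearly on $\dot A$.

\begin{prop}\label{lower}
The tensor \eqref{h} belongs to $\cH$. It satisfies $\cE(h,\varphi g)=0$ for all
$\varphi\in C^\infty_c(M)$, and
\be\label{key}
\cE(h,h)=-4\,|T^2|\,\cB(Y,Y).
\ee
\end{prop}
\pf

\step{Step 1: finite energy.}
We use the three local forms of $g_s$ in Lemma \ref{local}. Near an interior point of $R_j$,
\[
h=\text{smooth}+2\Omega^2\big((\eta+\dot b_j)\,dr^2+\eta\,dz^2\big).
\]
Here $d\eta$ is bounded, $\eta+\dot b_j=O(r)$ and $|\nabla(dr^2)|=O(1/r)$. So $h$ and $\nabla h$ are
bounded.

Near the node $a_i$, in the polar coordinates $(x,y)$ of Lemma \ref{local},
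\[
h=\text{smooth}+2W\big((\eta+\dot b_i)\,dx^2+(\eta+\dot b_{i-1})\,dy^2\big).
\]
Put $\delta=\sqrt{x^2+y^2}$. Since $\theta_i=2\arctan(x/y)$, we have $\eta+\dot b_i=O(x/\delta)$,
$\eta+\dot b_{i-1}=O(y/\delta)$ and $d\eta=O(1/\delta)$. Also $|\nabla(dx^2)|=O(1/x)$ and
$|\nabla(dy^2)|=O(1/y)$. So $h$ is bounded and $|\nabla h|=O(1/\delta)$, which is square integrable in
four dimensions.

At infinity $\p_sg_s=O(\rho^{-1})$, with derivative $O(\rho^{-2})$. Since $\tr Y=0$, we have
$\eta=O(r\rho^{-2})$ and $d\eta=O(\rho^{-2})$, while $|\nabla q|=O(1/r)$. So $h=O(\rho^{-1})$ and
$\nabla h=O(\rho^{-2})$.

By Lemma \ref{cutoff}, $h\in\cH$, and $\chi_kh\to h$ for cut--offs $\chi_k$ supported in $\{r>0\}$.

\step{Step 2: the linearised Einstein tensor.}
On $\{r>0\}$ the first term in \eqref{h} solves the linearised vacuum equations. The second is a
conformal change of $q$. By \eqref{ricci} it leaves $\Ric^v=0$ unchanged, and it leaves $K_q\,q$
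unchanged because $\eta$ is harmonic. Only the Hessian of $r$ varies. Thus $k=\Ric'(h)$ is horizontal,
with
\[
k_{rr}=-k_{zz}=\frac{\p_r\eta}{r},\qquad k_{rz}=\frac{\p_z\eta}{r}.
\]
It is trace--free, so $\Ein'(h)=k$ on $\{r>0\}$. Therefore
$\cE(h,\varphi g)=\lim\cE(h,\chi_k\varphi g)=0$.

\step{Step 3: localisation at the nodes.}
Only the trace--free horizontal part of $h$ pairs with $k$. Up to a multiple of $q$, the horizontal part
of $h$ is $2\Omega^2\,dV\,dz$. Hence
\[
\langle k,h\rangle\,\vol=2|T^2|\,\big(\p_rV\,\p_z\eta-\p_zV\,\p_r\eta\big)\,dr\,dz .
\]
This density is bounded with compact support, since $V$ is constant near the nodes. So
$\cE(h,h)=\lim\cE(h,\chi_kh)$ is its integral. In the polar coordinates $(d_i,\theta_i)$,
\[
\int\big(\p_rV\,\p_z\theta_i-\p_zV\,\p_r\theta_i\big)\,dr\,dz
=-\int_0^\pi\!\!\int_0^\infty\frac{\p V}{\p d_i}\,\mathrm{d}d_i\,\mathrm{d}\theta_i=\pi\dot a_i .
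\]
With \eqref{eta} this gives $\cE(h,h)=-4|T^2|\tr(\dot AY)$, which is \eqref{key} by \eqref{Y}.
\done

Suppose that $g$ is not hyper--K\"ahler. Then $S\neq\pm\Id$, and so $n\geq2$. By Propositions \ref{move}
and \ref{lower}, the trace--free matrices $\dot A$ produce a space of dimension $n-1$ to which Lemma
\ref{crit} applies. We conclude that
\be\label{geq}
\ind_T(g)\geq n-1 .
\ee

\section{Counting the invariant modes}\label{s6}
We now show that an invariant perturbation can destabilise $g$ only by moving the nodes.

\begin{prop}\label{upper}
A toric ALF instanton with $n$ nodes has $\ind_T\leq n-1$.
\end{prop}
\pf
Suppose that there are $n$ independent invariant negative modes. On their span $\beta h=0$ and
$\tr h=0$, so $\cE=\frac12Q$ is negative definite there.

\step{Step 1: the modes have no mixed part.}
The isometry $(\tau,\phi)\mapsto(-\tau,-\phi)$ commutes with $\Delta_L$, so we may take each mode to be
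even or odd. An odd invariant tensor with compact support in $\{r>0\}$ is tangent to a family
\[
q+J_{AB}(d\phi^A+s\alpha^A)(d\phi^B+s\alpha^B),\qquad (\phi^1,\phi^2)=(\tau,\phi),
\]
where the $\alpha^A$ are one--forms on the half--plane. These metrics have a fixed volume form, and their
scalar curvature is $-\frac14s^2J_{AB}\,d\alpha^A\cdot d\alpha^B\leq0$. The second derivative of the
total scalar curvature is $-\cE(h,h)$, so $\cE(h,h)\geq0$. By Lemma \ref{cutoff} the same holds for all
odd invariant $h\in\cH$. The modes are therefore even.

Approximating them in $\cH$, we obtain an $n$--dimensional space of even invariant tensors, compactly
supported in $\{r>0\}$, on which
\be\label{contra}
\cE(h,h)+\tfrac1{12}\big(\|d\tr h\|+2\|\beta h\|\big)^2<0\qquad(h\neq0).
\ee

\step{Step 2: conformal gauge.}
Put $\sigma=z+\mathrm ir$, and write the trace--free horizontal part of $h$ as
$\Omega^2(\mu\,d\bar\sigma^2+\bar\mu\,d\sigma^2)$. Extend $\mu$ to the plane by
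$\mu(\bar\sigma)=\overline{\mu(\sigma)}$, and let $F$ be its Cauchy transform, so that
$\p_{\bar\sigma}F=\mu$. Then $F$ is real on the real axis, and holomorphic near that axis and near
infinity.

The equations $F(a_1)=\dots=F(a_n)$ are $n-1$ real linear conditions on $h$. Choose $h\neq0$ in our space
satisfying them, and subtract a constant so that $F$ vanishes at the nodes. The vector field
$X=\operatorname{Re}F\,\p_z+\operatorname{Im}F\,\p_r$ is then smooth on $M$. On the rods this follows
from the reflection symmetry of $F$. At a node, where $\sigma-a_i=\frac12(y+\mathrm ix)^2$, its
components are $x$ and $y$ times smooth functions of $(x^2,y^2)$.

At infinity $X$ is a constant multiple of $\p_z$ up to $O(\rho^{-1})$. So $\mathcal L_Xg=O(\rho^{-2})$
by Lemma \ref{local}, with corresponding decay of the derivatives. The horizontal part of
$h-\mathcal L_Xg$ is a multiple of $q$, and we can write
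\[
h-\mathcal L_Xg=\varphi g+h_0,\qquad h_0=2\alpha q+J\Theta,\qquad \tr\Theta=0 .
\]
Outside the support of $h$ we have $\varphi=-\operatorname{Im}F/r$. Hence $\varphi$ and $h_0$ are smooth
on $M$ and decay like $\rho^{-2}$. It follows that $\alpha=\frac14\tr h_0$ and
$\tr\Theta^2=|h_0|^2-8\alpha^2$ are smooth as well.

\step{Step 3: positivity.}
The perturbation $h_0$ preserves $r$ and the conformal class of $q$. By \eqref{htrace}, $\Ein'(h_0)$ has
zero horizontal trace, so it pairs only with $J\Theta$. The variation of $C$ is $d\Theta+[C,\Theta]$,
and \eqref{ricci} gives
\[
\langle\Ein'(h_0),h_0\rangle=-\tfrac14\operatorname{div}_gd(\tr\Theta^2)
+\tfrac12\tr\big(d\Theta\cdot(d\Theta+[C,\Theta])\big).
\]
With respect to $J$, the matrix $d\Theta+\frac12[C,\Theta]$ is symmetric and $[C,\Theta]$ is skew. The
last term is therefore
\[
\tfrac12\big|d\Theta+\tfrac12[C,\Theta]\big|^2+\tfrac18\big|[C,\Theta]\big|^2\geq0 .
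\]
The divergence integrates to zero, so $\cE(h_0,h_0)\geq0$. Using \eqref{conf} and the gauge invariance
of $\cE$,
\begin{align*}
\cE(h,h)&=\cE(h_0,h_0)+2\cE(h,\varphi g)-\cE(\varphi g,\varphi g)\\
&\geq3\|d\varphi\|^2-\big(\|d\tr h\|+2\|\beta h\|\big)\|d\varphi\|
\ \geq\ -\tfrac1{12}\big(\|d\tr h\|+2\|\beta h\|\big)^2 .
\end{align*}
This contradicts \eqref{contra}.
\done

Proposition \ref{upper} and \eqref{geq} give $\ind_T=n-1$ whenever $S\neq\pm\Id$. The remaining case
$S=\pm\Id$ is multi--Taub--NUT, which is stable by \cite{Wang,DWW}. This completes the proof of Theorem
\ref{main}.

\section{Catalogue of negative modes}\label{s7}
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|p{0.46\textwidth}|c|p{0.26\textwidth}}
$n$ & Instanton & $\ind_T$ & Previously known\\ \hline
any & multi--Taub--NUT & $0$ & stable\\ \hline
$2$ & Schwarzschild, Kerr, Taub--bolt & $1$ & unstable \cite{GPY,MPS,Young}\\ \hline
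$3$ & Chen--Teo \cite{CT} & $2$ & unstable \cite{BO}\\ \hline
$4$ & Li--Sun \cite{LS}, and the ALF instanton of \cite{ADN2} & $3$ & ---\\ \hline
$>4$ & Li--Sun \cite{LS} & $n-1$ & ---
\end{tabular}
\end{center}
\medskip
If the two numerical candidates with five nodes in \cite{DMT} are instantons, then each has four
invariant negative modes.

\section{Conclusions}
Among toric ALF instantons, linear stability is equivalent to special holonomy. When the holonomy is
generic there is one invariant negative mode for each finite rod, so the Li--Sun instantons have
arbitrarily large index. There is also a Lorentzian consequence. If $\Delta_Lh=-\kappa^2h$, then
$e^{\kappa t}h$ solves the linearised vacuum equations on the static Kaluza--Klein spacetime $-dt^2+g$.
That spacetime therefore has at least $b_2(M)$ exponentially growing modes unless $g$ is
hyper--K\"ahler.

Three questions are left open. For the full index we prove only $\ind(g)\geq b_2(M)$, since modes which
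are not torus--invariant have not been excluded. We have not treated asymptotically locally Euclidean
ends, for which no non--hyper--K\"ahler toric example is known (see \cite{ADN3}). Finally, the method
says nothing about instantons without a torus action.

\appendix
\section{Estimates near the axes and at infinity}\label{app}
Call a function on a cone in $\R^3$ a symbol of order $m$ if its derivatives of order $k$ are
$O(\rho^{m-k})$ for all $k$.

\begin{lemma}\label{local}
Let $g_s$ be the family of \S\ref{s5}, and let $\hat g_s$ stand for a smooth family of smooth tensors
on the open subset of $M$ under consideration.
\begin{enumerate}
\item[(i)] Near an interior point of $R_j$ we have $g_s=\hat g_s+(1-e^{-2b_j})\,\Omega_s^2\,dr^2$.
\item[(ii)] Near the node $a_i$, define $x,y\geq0$ by $z-a_i+\mathrm ir=\frac12(y+\mathrm ix)^2$. Then
\[
g_s=\hat g_s+W_s\big((1-e^{-2b_i})\,dx^2+(1-e^{-2b_{i-1}})\,dy^2\big),
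\]
where $W_s=(x^2+y^2)\,\Omega_s^2$ is positive and smooth in $(s,x^2,y^2)$.
\item[(iii)] The end of $M$ is covered by two regions, each locally the product of a line and a cone in
$\R^3$, in which the components of $g_s$ minus the flat metric, and of $\p_sg_s$, are symbols of order
$-1$.
\end{enumerate}
\end{lemma}
\pf
By \eqref{G} and \eqref{Jrat}, the entries of $J$ and the function $\Omega^2\det D$ are rational in $z$,
the $d_i$ and the data. Their only denominator is $\det G$, which has no zeros on the closed half--plane.

(i) The coefficients of $g_s$ are smooth in $(s,z,r^2)$. Let $l_j$ be the rod vector of $g$, and
$\phi_1$ the angle along it. By Propositions \ref{rods} and \ref{move}, $J_s(l_j,\cdot)$ is divisible by
$r^2$ and
\[
J_s(l_j,l_j)=e^{-2b_j}\Omega_s^2r^2+O(r^4).
\]
The claim follows because $dr^2+r^2d\phi_1^2$, $r\,dr$ and $r^2d\phi_1$ are smooth.

(ii) Here $V$ is constant, so after the pull--back $d_i=\frac12(x^2+y^2)$, and the other $d_k$ are smooth
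in $(s,x^2,y^2)$. So are $J_s$ and $W_s$, and the horizontal metric is $W_s(dx^2+dy^2)$. In the basis
$(l_i,l_{i-1})$, with angles $(\phi_1,\phi_2)$, the conditions in (i) on the two rods give
\[
J_s=e^{-2b_i}W_s\,x^2d\phi_1^2+e^{-2b_{i-1}}W_s\,y^2d\phi_2^2+\dots,
\]
where the dots are a quadratic form in $x^2d\phi_1$ and $y^2d\phi_2$ with coefficients smooth in
$(s,x^2,y^2)$. This proves (ii). In both (i) and (ii) the case $s=0$ shows that $g$ is smooth in these
polar coordinates, so they are compatible with the smooth structure of $M$.

(iii) Put $z=\rho\cos\theta$. For large $\rho$ we have $V=0$, and $G/\rho$ and $B_\pm/\rho$ are smooth in
$(s,\rho^{-1},\cos\theta)$, with $G/\rho\to\Id$. Hence so are $E$, $\omega$ and $\Omega^2$, with
$E,\Omega^2\to1$. Now
\[
g_s=\Omega^2(dr^2+r^2d\phi^2+dz^2)+E^{-1}(d\tau+\omega\,d\phi)^2+(E-\Omega^2)\,r^2d\phi^2 .
\]
On $R_n$ both $\omega$ and $E-\Omega^2$ vanish. For $\theta<2\pi/3$ they are thus smooth multiples of
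$r^2\rho^{-2}$ and $r^2\rho^{-3}$ respectively. As $r^2d\phi$ has linear Cartesian components, the claim
holds in this cone.

On $R_0$ formula \eqref{lambda} gives $E=\Omega^2$ and $\omega=\omega_0$, where the constant $\omega_0$ is
independent of $s$ because $b_0=0$. Replacing $\tau$ by $\tau+\omega_0\phi$ deals with the cone
$\theta>\pi/3$.
\done

\begin{lemma}\label{cutoff}
There are invariant functions $0\leq\chi_k\leq1$, compactly supported in $\{r>0\}$ and tending to $1$
there, with the following property. If $h$ is smooth on $\{r>0\}$, with $|h|\leq\mathrm{const}/(1+\rho)$
and $\int_{r>0}|\nabla h|^2\,\vol<\infty$, then $h\in\cH$ and $\chi_kh\to h$ in $\cH$. In particular,
tensors compactly supported in $\{r>0\}$ are dense in $\cH$.
\end{lemma}
\pf
Let $\chi_k$ be the product of a cut--off on $k<\rho<2k$ and a logarithmic cut--off in $r$ on
$k^{-2}<r<k^{-1}$. The factor $\Omega$ drops out of $|d\chi_k|^2\,\vol$, and
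\[
\int\frac{|d\chi_k|^2}{(1+\rho)^2}\,\vol
=|T^2|\int\frac{(\p_r\chi_k)^2+(\p_z\chi_k)^2}{(1+\rho)^2}\,r\,dr\,dz
=O\Big(\frac1k+\frac1{\log k}\Big).
\]
So $\|d\chi_k\otimes h\|\to0$. The other terms in the norm of $(1-\chi_k)h$ tend to zero by dominated
convergence, since $(1+\rho)^{-4}$ is integrable on $M$.
\done

\end{document}
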